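# Compactness for generalized Seiberg–Witten equations with arbitrary gauge group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a compactness theorem for generalized Seiberg–Witten equations in dimensions three and four, for every compact connected gauge group and every quaternionic representation. After rescaling, an unbounded sequence of solutions has a subsequence that converges, uniformly and in energy, to a Hölder continuous Fueter section of the singular hyperkähler quotient. This extends Taubes's compactness theorems for flat complex connections and for the Kapustin–Witten and Vafa–Witten equations from $SU(2)$ to arbitrary rank. As an application, multivalued harmonic forms are the only obstruction to an a priori $C^0$ bound for the Higgs field in Haydys's five-dimensional Floer theory.

## 1. Introduction

### 1.1. The problem and earlier results

Haydys [H] proposed to associate a Fukaya–Seidel category with a three-manifold, and Floer groups with a four-manifold, for any compact Lie group $G$. The generators are flat $G^{\mathbb C}$-connections and solutions of the Vafa–Witten equations. The structure maps count solutions of a five-dimensional equation, found independently by Witten [W].

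The analysis of Haydys's finite-dimensional model starts from an a priori $C^0$ estimate. In gauge theory this estimate can fail, because the Higgs field can be unbounded. The first question is therefore what unbounded sequences converge to. The same question arises for every generalized Seiberg–Witten equation. On general Riemannian manifolds it has been answered in the following cases.

* For $G=SU(2)$ or $SO(3)$, Taubes treated complex connections on three-manifolds [T1], the Kapustin–Witten equations [T2], and the Vafa–Witten equations [T4].
* For $G=U(1)$ with several spinors, it was answered by Haydys–Walpuski [HW] in dimension three and by Taubes [T3] in dimension four.
* Walpuski–Zhang [WZ] proved a three-dimensional theorem under an analytic hypothesis. They verified the hypothesis in the three-dimensional cases above and for the $\mathrm{ADHM}_{1,2}$ equation. This partially confirmed a conjecture of Doan–Walpuski [DW, Conjecture 5.26].

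In several of these cases Parker [P] improved the convergence, and the zero sets of the limits are studied in [T5, Z]. Higher-rank results are known on Kähler manifolds, where holomorphic spectral covers are available [He, C].

We impose no hypothesis on the rank, the representation or the metric.

### 1.2. The equations

Let $S$ be a Euclidean space with orthogonal complex structures $I_1,I_2,I_3$ satisfying the quaternion relations. Let a compact Lie group $G$ act orthogonally on $S$, commuting with the $I_a$. Using an invariant inner product on $\mathfrak g$, put
$$\omega_a(v,w)=\langle I_av,w\rangle,\qquad \langle\mu_a(y),\xi\rangle=\omega_a(\xi y,y),\qquad Z=\mu^{-1}(0),\qquad X=Z/G .$$
For $\zeta\in\mathbb R^3\otimes\mathfrak g$ put $\gamma(\zeta)=\sum I_a\zeta_a$, so that $\langle\gamma(\zeta)y,y\rangle=\langle\zeta,\mu(y)\rangle$.

The geometric data are the usual ones (compare [WZ]). The group $G$ is connected and normal in a compact group $K$, which acts on $S$ in the same way and has a central element $-1$ acting as $-\mathrm{id}$. The manifold $M$ is a closed, connected, oriented Riemannian four-manifold with a $(\mathrm{Spin}(4)\times K)/\pm1$ structure. A connection on the associated $K/\langle G,-1\rangle$-bundle is fixed.

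These data give spinor bundles $\mathbf S^\pm$ with fibre $S$, and bundles $\mathbf Z\subset\mathbf S^+$ and $\mathbf X=\mathbf Z/G$. We consider connections $A$ inducing the Levi-Civita connection and the fixed connection, and write $F_A$ for the $\mathfrak g$-component of the curvature. In a local trivialization,
$$\nabla_A=d+A+b,\qquad D_A=\sum_{i=0}^3\gamma_i\nabla_{A,e_i},\qquad D_A^*D_A=\nabla_A^*\nabla_A+\gamma(F_A^+)+\mathcal R. \tag{1.1}$$
Here $\gamma_0=1$, $\gamma_a=I_a$, and $\Lambda^+$ is suitably identified with $\mathbb R^3$. The terms $b$ and $\mathcal R$ are independent of $A$ and commute with $G$. The values of $b$ are skew and normalize the span of the $I_a$.

The **generalized Seiberg–Witten equation** for $A$ and $\Phi\in\Gamma(\mathbf S^+)$ is
$$D_A\Phi=0,\qquad F_A^+=\mu(\Phi). \tag{1.2}$$
For an arbitrary smooth pair, put
$$k(A,\Phi)=|D_A\Phi|^2+|F_A^+-\mu(\Phi)|^2 .$$
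The *three-dimensional case* means that $M=Y\times S^1$ and that all data and pairs are pulled back from $Y$.

The *adjoint case* is $S=\mathbb H\otimes\mathfrak g$ and $\mathbf S^+=\mathbf V\otimes\operatorname{ad}P$. Taking $\mathbf V=\mathbb R\oplus\Lambda^+$ gives the Vafa–Witten equations. Taking $\mathbf V=T^*M$ gives the Kapustin–Witten equations
$$(F_A-\tfrac12[\Phi\wedge\Phi])^+=0,\qquad (d_A\Phi)^-=0,\qquad d_A^*\Phi=0. \tag{1.3}$$
In dimension three these include the flat $G^{\mathbb C}$-connections $A+i\Phi$ with $d_A^*\Phi=0$.

### 1.3. Results

A **Fueter section** is a section $u$ of $\mathbf X$ with a covariant derivative $\nabla u\in L^2$ such that $\sum\gamma_i\nabla_iu=0$ almost everywhere. The derivative is defined in §2.

For $y\in Z$, let $\mathfrak h_y$ be the Lie algebra of the stabilizer $G_y$. Decompose orthogonally
$$S=\mathbb H\,\mathfrak gy\oplus S_0(y)\oplus S_1(y),$$
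where $S_0(y)$ is the part of $(\mathbb H\,\mathfrak gy)^\perp$ annihilated by $\mathfrak h_y$. Call $y$ **regular** if the $\mathfrak h_y$-component of $\mu$ vanishes on $S_1(y)$ only at $0$. Points with finite stabilizer are regular. In the adjoint case, $y$ is regular exactly when $\mathfrak h_y$ is a Cartan subalgebra.

The basic estimate holds for all pairs, whether or not they solve (1.2).

**Theorem A.** *There are $\alpha\in(0,1)$ and $C,\rho_0>0$ such that every smooth pair $(A,\Phi)$ satisfies, for all $x\in M$ and $\rho\le\rho_0$,*
$$\int_{B_\rho(x)}|\nabla_A\Phi|^2+|\mu(\Phi)|^2\le C\rho^{2+2\alpha}\int_M|\Phi|^2+C\Big(1+\int_Mk(A,\Phi)\Big).$$

**Theorem B.** *Let $(A_n,\Phi_n)$ be smooth pairs with $r_n=\|\Phi_n\|_{L^2}\to\infty$ and $\int_Mk(A_n,\Phi_n)=o(r_n^2)$. Put $\phi_n=\Phi_n/r_n$. After passing to a subsequence, the following hold.*

1. *There is a Fueter section $u$ of class $C^{0,\alpha}$ with $\|u\|_{L^2}=1$, whose zero set has Hausdorff codimension at least two. After measurable gauge transformations,*
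$$\phi_n\to u,\qquad \nabla_{A_n}\phi_n\to\nabla u,\qquad r_n^{-1}F^+_{A_n}\to0\qquad\text{strongly in }L^2 .$$
2. *If the pairs solve (1.2), then $[\phi_n]\to u$ uniformly on all of $M$, as sections of $\mathbf S^+/G$.*
3. *Suppose the pairs solve (1.2). Let $U$ be one of the following open sets:*
   * *(a) the set where $u$ is regular, in the three-dimensional case;*
   * *(b) the set where $u$ has finite stabilizer, in general;*
   * *(c) the set where $u$ is regular, for the equations (1.3).*

   *Let $U'\Subset U$ and $4<p<\infty$. On $U'$, modulo gauge and a further subsequence, $(A_n,\phi_n)$ converges weakly in $W^{1,p}\times W^{2,p}$ to a pair $(A,\phi)$ with $D_A\phi=0$ and $[\phi]=u$. Moreover $\operatorname{dist}(\Phi_n,\mathbf Z)$ is bounded on $U'$ without rescaling.*

For the $\mathrm{ADHM}_{1,k}$ equation, $X=\operatorname{Sym}^k\mathbb H$ and $k$-tuples of distinct points are regular. Thus for every $k$ the fundamental spinor stays locally bounded wherever the $k$ sheets of the limit are distinct, as predicted in [DW].

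In the adjoint case we also control the full branching set. Let $\mathfrak t$ be a Cartan subalgebra and $W$ the Weyl group, so that $\mathbf X=(\mathbf V\otimes\mathfrak t)/W$.

**Theorem C.** *In the adjoint case, let $u$ be a Fueter section. There is a closed set $\Sigma$ of Hausdorff codimension at least two with the following properties. The conjugacy class of the stabilizer of $u$ is constant on $M\setminus\Sigma$. Near every point of $M\setminus\Sigma$, the section $u$ is represented by a smooth section of $\mathbf V\otimes\mathfrak t$ solving the linear Dirac equation.*

We call Fueter sections of $(T^*Y\otimes\mathfrak t)/W$ or $(\Lambda^+\otimes\mathfrak t)/W$ **multivalued harmonic forms**. For $SU(N)$ such an object consists, off $\Sigma$, of $N$ harmonic forms with sum zero, permuted by monodromy. For $N=2$ it is a $\mathbb Z/2$ harmonic form.

Finally, consider the Haydys–Witten equations
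$$\iota_vF_A=\delta_A^+B,\qquad F_A^+-\nabla^A_vB=\sigma(B,B), \tag{1.4}$$
normalized as the dimensional reduction of the $\mathrm{Spin}(7)$-instanton equation [H, §3]. Let $N$ be a closed oriented Riemannian manifold of dimension three or four. Let $\mathbb D$ be the unit ball in $\mathbb R^{5-\dim N}$ and $v$ a constant unit vector tangent to $\mathbb D$. On a fixed bundle over $N\times\mathbb D$, define the energy
$$\mathcal E(A,B)=\int_{N\times\mathbb D}\sum_j|\iota_{\partial_j}F_A|^2+|\nabla^A_{\partial_j}B|^2,$$
where $\partial_j$ runs over the coordinate directions of $\mathbb D$.

**Theorem D.**

1. *Let $(A_n,B_n)$ solve (1.4), with $r_n=\|B_n\|_{L^2}\to\infty$ and $\mathcal E(A_n,B_n)=o(r_n^2)$. Then a subsequence of $[B_n/r_n]$ converges in $L^2$ to the pullback of a nonzero multivalued harmonic form on $N$. This is a one-form if $\dim N=3$ and a self-dual two-form if $\dim N=4$.*
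2. *If $N$ carries no such form, there is a constant $C$ such that every solution satisfies*
$$\sup_{N\times\frac12\mathbb D}|B|^2\le C\big(1+\mathcal E(A,B)\big).$$

We do not construct Haydys's invariants, which also requires an analysis of bubbling, transversality and gluing. We do not claim convergence of the connections outside the cases in B(3). For the Vafa–Witten equations this is not expected even for $SU(2)$; see [P, §1].

### 1.4. Method

We construct the limit first, using only gauge invariant functions. The energy of a Fueter section is a null Lagrangian, and we show that this remains true through the singularities of $X$ (§3). This excludes loss of energy, even for fields that escape to infinity in $S$ (§4), and yields Theorem A. Uniform convergence follows from a De Giorgi argument. No bound on $F_A^-$ is used before §8.

The scheme of §§4–6 is modelled on Almgren's theory of multivalued functions [A, DS].

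Throughout, $\Delta=\operatorname{div}\nabla$, and $\operatorname{avg}$ denotes the mean value.

## 2. Gauge invariant derivatives

We have
$$\langle (d\mu_a)_y(v),\xi\rangle=2\omega_a(\xi y,v),\qquad \omega_a(\xi y,\eta y)=\tfrac12\langle\mu_a(y),[\xi,\eta]\rangle. \tag{2.1}$$
Hence, for $y\in Z$, the four spaces $\mathfrak gy$ and $I_a\mathfrak gy$ are mutually orthogonal. The space
$$Q_y=S^{G_y}\cap(\mathbb H\,\mathfrak gy)^\perp$$
is quaternionic and contains $y$. Call a vector **tangential** at $y$ if it lies in
$$S^{G_y}\cap\ker d\mu_y=Q_y\oplus(\mathfrak gy)^{G_y}.$$
The vectors $by$ are tangential, because $b$ commutes with $G$ and its flow preserves $Z$.

A **flat jet** on an open subset of $\mathbb R^4$ is a pair $(\phi,q)$ of $L^2_{\rm loc}$ maps, with values in $S$ and $S^4$, such that
$$\partial_i(f\circ\phi)=df_\phi(q_i)\qquad\text{for all $G$-invariant } f\in C_c^\infty(S). \tag{2.2}$$
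In the flat setting we allow $G$ to be disconnected.

A **jet** on an open subset of $M$ is a pair $(\phi,p)$ such that $(\phi,p-b\phi)$ is a flat jet in local coordinates and trivializations. By approximation, the chain rule extends to invariant functions that also depend smoothly on $x$, so this notion is independent of choices. Every smooth pair gives a jet $(\Phi,\nabla_A\Phi)$. Measurable gauge transformations take jets to jets.

We use three properties of flat jets.

**(J1)** By cutoff and mollification, (2.2) holds for invariant $C^1$ functions with $|df_y|\le C(1+|y|)$. If $f$ is invariant and $1$-Lipschitz, then $f\circ\phi\in W^{1,2}_{\rm loc}$ and $|\nabla(f\circ\phi)|\le|q|$.

**(J2)** For $1<s\le2$ and every ball $B$, there is a value $T$ of $\phi$ with
$$\|\operatorname{dist}(\phi,GT)\|_{L^{4s/(4-s)}(B)}\le C_s\|q\|_{L^s(B)}.$$
To see this, apply the usual potential estimate to the distances from a countable dense set of orbits. It gives $\operatorname{dist}(\phi(x),G\phi(x'))\le C(P(x)+P(x'))$ almost everywhere, where $P(x)=\int_B|x-z|^{-3}|q(z)|\,dz$. Choose $x'$ with $P(x')\le\operatorname{avg}_BP$ and use the Hardy–Littlewood–Sobolev inequality.

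**(J3)** Suppose $(\phi_n,q_n)$ is bounded in $L^2(B)$. After passing to a subsequence and applying measurable gauge transformations, $\phi_n\to\phi$ almost everywhere and in $L^2$, $q_n\rightharpoonup q$ in $L^2$, and $(\phi,q)$ is a jet.

Indeed, $|\phi_n|$ and all $f\circ\phi_n$ are bounded in $W^{1,2}$. Countably many $f$ separate orbits, so by Rellich's theorem $[\phi_n]$ subconverges almost everywhere in $S/G$. Choose a measurable lift $\phi$ of the limit, and a measurable gauge minimizing $|\phi_n-\phi|$ pointwise. The $L^4$ bound on $|\phi_n|$ gives $L^2$ convergence, and (2.2) passes to the limit.

**Lemma 2.1.** *Let $(u,p)$ be a jet with $u\in Z$ almost everywhere, and let $\nabla u$ be the orthogonal projection of $p$ to $Q_u$. Then $(u,\nabla u)$ is a jet, and $\nabla u$ depends only on $u$. If $\sum\gamma_ip_i=0$, then $\sum\gamma_i\nabla_iu=0$.*

*Proof.* By the slice theorem, the gradients at $y$ of invariant functions fill out the space $S^{G_y}\cap(\mathfrak gy)^\perp$. So (2.2) involves only the projection $q^0$ of $q=p-bu$ to this space, and it determines $q^0$.

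For a compactly supported equivariant map $\xi:S\to\mathfrak g$, the invariant function $\langle\mu_a,\xi\rangle$ vanishes on $Z$. Hence $\langle d\mu_a(q^0),\xi(u)\rangle=0$ almost everywhere. The values $\xi(y)$ fill out $\mathfrak g^{G_y}$, and $d\mu_a(q^0)\in\mathfrak g^{G_u}$. Using a countable dense family of maps $\xi$, we get $d\mu(q^0)=0$, so $q^0\in Q_u$.

Since $bu$ is tangential, $\nabla u-bu$ also has projection $q^0$. The last assertion holds because $Q_u$ is quaternionic. ∎

This defines $\nabla u$, and hence Fueter sections. In the flat setting we speak of **Fueter maps**. Since $I_au\in Q_u$,
$$\omega_a(u,p)=\omega_a(u,\nabla u). \tag{2.3}$$

Put $\omega_{ij}(v,w)=\langle\gamma_iv,\gamma_jw\rangle$ for $i\ne j$, and $\omega_{ii}=0$. For $i\neq j$, the form $\omega_{ij}=-\omega_{ji}$ is one of the $\pm\omega_a$. Define a vector field $J$ and an energy density $e$ by
$$J_i(\phi,p)=-\sum_j\omega_{ij}(\phi,p_j)=\langle\phi,p_i\rangle-\Big\langle\gamma_i\phi,\sum_j\gamma_jp_j\Big\rangle,\qquad e=|p|^2+\tfrac12|\mu(\phi)|^2 .$$
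For a smooth pair, (1.1) gives
$$\operatorname{div}J=|\nabla_A\Phi|^2-|D_A\Phi|^2+\langle F_A^+,\mu(\Phi)\rangle+\langle\mathcal R\Phi,\Phi\rangle .$$
Consequently the jet $(\phi,p)=(\Phi,\nabla_A\Phi)$ satisfies, with $k=k(A,\Phi)$,
$$e+\langle\mathcal R\phi,\phi\rangle\le\operatorname{div}J+k,\qquad \Big|\sum\gamma_ip_i\Big|^2\le k. \tag{2.4}$$

## 3. A Stokes formula on the singular quotient

Fix $a$ and write $I=I_a$ and $\omega=\omega_a$. Let $\vartheta_y=\omega(y,\cdot)$, an invariant one-form on $S$. The next lemma says that $\vartheta$ is almost exact near an orbit, uniformly over all orbit types. Inequality (3.1) is a relative of the equivariant isoperimetric inequalities of Gaio–Salamon and Ziltener.

**Lemma 3.1.** *There is a constant $C$ with the following property. For every $T\in S$ there is an invariant $C^1$ function $h$, with $C$-Lipschitz differential, such that*
$$|\vartheta_y-dh_y|\le C\big(\operatorname{dist}(y,GT)+|\mu(T)|^{1/2}\big)\qquad\text{for all }y\in S.$$

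*Proof.* We first show that
$$|\omega(y,gy)|\le C\big(|gy-y|^2+|\mu(y)|\big)\qquad\text{for all }y\in S,\ g\in G. \tag{3.1}$$
By compactness it suffices to treat $g$ near a fixed $g_0$. Such a $g$ is conjugate to $g_0e^\xi$, with $\xi$ small and fixed by $\operatorname{Ad}g_0$. So we may assume $g=g_0e^\xi$.

Diagonalize $g_0$ and $\xi$ simultaneously on the Hermitian space $(S,I)$. Write $y=\sum y_j$ with $g_0y_j=e^{I\beta_j}y_j$ and $\xi y_j=t_jIy_j$. Then
$$\omega(y,gy)+\langle\mu_a(y),\xi\rangle=\sum_j\big(\sin(\beta_j+t_j)-t_j\big)|y_j|^2 .$$
For small $t$ we have $|\sin(\beta_j+t)-t|\le C(g_0)|e^{i(\beta_j+t)}-1|^2$. If $e^{i\beta_j}=1$ this is Taylor's formula, and otherwise the right side is bounded below. This proves (3.1).

By homogeneity assume $|T|=1$; the case $T=0$ is trivial. Put $\delta=|\mu(T)|^{1/2}$. Let $E$ be a maximal $\delta$-separated subset of $GT$, or all of $GT$ if $\delta=0$. For $y,z\in E$, (3.1) gives
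$$|\vartheta_y-\vartheta_z|\le|y-z|,\qquad |\vartheta_y(z-y)|=|\omega(y,z)|\le C|y-z|^2 .$$
These are the hypotheses of Whitney's $C^{1,1}$ extension theorem [S, Chapter VI, §2] for the data $h=0$, $dh=\vartheta$ on $E$. We obtain $h$ on $S$ with $dh$ uniformly Lipschitz. The form $\vartheta-dh$ is uniformly Lipschitz and vanishes on $E$, which gives the estimate. Averaging $h$ over $G$ preserves both bounds. ∎

**Proposition 3.2.** *Let $(u,q)$ be a flat jet with $u\in Z$ and $q$ tangential almost everywhere. Then, as distributions,*
$$\partial_i\,\omega(u,q_j)-\partial_j\,\omega(u,q_i)=2\omega(q_i,q_j).$$

*Proof.* Let $f_\varepsilon$ be the mollification of the left side. We show that $f_\varepsilon$ is dominated in $L^1_{\rm loc}$ and converges almost everywhere to the right side.

*Domination.* We follow the maximal function argument of [CLMS]. Take $T\in Z$ from (J2) on $B_\varepsilon(x)$ with $s=8/5$, and $h$ from Lemma 3.1. Subtracting the closed form $d(h\circ u)$ from $\vartheta_u(q)$ and using Hölder's inequality gives
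$$|f_\varepsilon(x)|\le\frac C\varepsilon\operatorname{avg}_{B_\varepsilon(x)}\big(\operatorname{dist}(u,GT)\,|q|\big)\le C\big(\operatorname{avg}_{B_\varepsilon(x)}|q|^{8/5}\big)^{5/4}.$$
By the maximal theorem in $L^{5/4}$, the supremum of the right side over small $\varepsilon$ is locally integrable.

*The pointwise limit.* Fix $T\in Z$, and put $H=G_T$ and $N_T=(\mathfrak gT)^\perp$. Points near $GT$ have the form $g(T+w)$ with $w\in N_T$ small. Define $L(g(T+w))=T+w^H$, where $w^H$ is the $H$-fixed part of $w$. Extend $L$ to a smooth, invariant, compactly supported map $S\to S$, and put $\beta=\omega(L,dL)$. For small $\delta$ let
$$Z_T=Z\cap G\{T+w: w\in N_T^H,\ |w|\le\delta\}.$$
This is a neighbourhood of $GT$ among the points of $Z$ of the same orbit type. So countably many such sets cover $Z$.

Let $y=T+w\in Z_T$ with $w\in N_T^H$. Write a vector as $v=\xi y+v'$, with $\xi\perp\mathfrak h_T$ and $v'\in N_T$. Since $\mu(y)=0$ and $Iy$ is fixed by $H$,
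$$\vartheta_y(v)=\omega(y,v'^H)=\beta_y(v).$$
If $v$ is tangential, then $v'$ is fixed by $H$, so $dL(v)=v-\xi y$. By (2.1), $\omega(dL(v_1),dL(v_2))=\omega(v_1,v_2)$ for tangential $v_1,v_2$.

Since $L\circ u\in W^{1,2}_{\rm loc}$, the form $\beta_u(q)$ has exterior derivative $2\omega(dL(q_i),dL(q_j))\in L^1_{\rm loc}$. On $u^{-1}(Z_T)$ this equals $2\omega(q_i,q_j)$.

The form $\vartheta-\beta$ is Lipschitz and vanishes on $Z_T$. Hence $|(\vartheta-\beta)_u(q)|\le C\ell\,|q|$, where $\ell=\operatorname{dist}(u,Z_T)\in W^{1,2}_{\rm loc}$. At almost every zero $x$ of $\ell$ we have $\operatorname{avg}_{B_\varepsilon(x)}\ell^2=o(\varepsilon^2)$, by $L^2$-differentiability, and $\operatorname{avg}_{B_\varepsilon(x)}|q|^2=O(1)$. At such points $\vartheta-\beta$ contributes $o(1)$ to $f_\varepsilon(x)$. Thus $f_\varepsilon\to2\omega(q_i,q_j)$ almost everywhere on each set $u^{-1}(Z_T)$. ∎

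**Corollary 3.3.** *Let $u$ be a Fueter section, and put $\Theta_{ij}=2\langle\nabla_iu,\nabla_ju\rangle-\delta_{ij}|\nabla u|^2$. Then*
$$\tfrac12\Delta|u|^2=\operatorname{div}J=|\nabla u|^2+\langle\mathcal Ru,u\rangle, \tag{3.2}$$
$$|\operatorname{div}\Theta|\le C\big(|u||\nabla u|+|u|^2\big). \tag{3.3}$$
*For Fueter maps, $\mathcal R=0$ and $\operatorname{div}\Theta=0$.*

*Proof.* Write $\boldsymbol\omega=(\omega_1,\omega_2,\omega_3)$, so that $\lambda=\boldsymbol\omega(u,\nabla u)$ is a $\Lambda^+$-valued one-form. Then
$$d^\nabla\lambda(e_i,e_j)=2\boldsymbol\omega(\nabla_iu,\nabla_ju)+\boldsymbol\omega\big(u,F_b(e_i,e_j)u\big). \tag{3.4}$$
For smooth $u$ and $\nabla=d+b$ this is the Leibniz rule. After substituting $\nabla u=q+bu$, its verification uses only Proposition 3.2 and the chain rule for the invariant quadratic functions $\boldsymbol\omega(u,b_ju)$. Both apply here, since $q$ is tangential.

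Contracting (3.4) as in the definition of $J$ gives $\operatorname{div}J=|\nabla u|^2-|\sum\gamma_i\nabla_iu|^2+\langle\mathcal Ru,u\rangle$. The Fueter equation also gives $J=\frac12\nabla|u|^2$. This proves (3.2).

Put $\Omega_{ik;jl}=\omega_{ik}(\nabla_ju,\nabla_lu)$. The Fueter equation gives
$$\langle\nabla_iu,\nabla_ju\rangle=\langle\gamma_i\nabla_ju,\gamma_i\nabla_iu\rangle=-\sum_k\Omega_{ik;jk}.$$
Applying $d^\nabla$ to (3.4) shows that
$$\nabla_i\Omega_{ik;jk}+\nabla_j\Omega_{ik;ki}+\nabla_k\Omega_{ik;ij}=O(|u||\nabla u|+|u|^2),$$
with zero on the right in the flat case. Sum over $i$ and $k$. The first and third terms each give $-\sum_i\nabla_i\langle\nabla_iu,\nabla_ju\rangle$, and the second gives $\nabla_j|\nabla u|^2$. This is (3.3). ∎

In particular, Fueter sections satisfy (2.4) with $k=0$.

## 4. Compactness without an $L^2$ bound

Normalizing a field by its energy on a small ball can send its values to infinity in $S$. The next lemma replaces Almgren's splitting of a multivalued function into distant clusters. Give $G$ a bi-invariant Riemannian distance, truncated at $1$.

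**Lemma 4.1.** *Let $T_n\in S$. After passing to a subsequence and replacing $T_n$ by $g_nT_n+O(1)$ with $g_n\in G$, there are a closed subgroup $H$ fixing every $T_n$ and numbers $R_n\to\infty$ such that*
$$|gT_n-T_n|\ge R_n\operatorname{dist}(g,H)\qquad\text{for all }g\in G.$$

*Proof.* We use induction on the dimension and the number of components of $G$. We may discard the $G$-fixed summand of $S$. If a subsequence of $T_n$ is bounded, replace it by $0$ and take $H=G$.

Otherwise we may assume $|T_n|\to\infty$ and $T_n/|T_n|\to v$. Then $G'=G_v$ is a proper subgroup. Moving $T_n$ in its orbit so as to maximize $\langle T_n,v\rangle$, we arrange $T_n\in(\mathfrak gv)^\perp$. Apply the inductive hypothesis to $G'$ acting on $(\mathfrak gv)^\perp$, obtaining $H$ and $R_n'$. We still have $T_n/|T_n|\to v$.

The nearest point projection to $Gv$ is Lipschitz near $Gv$ and sends $gT_n/|T_n|$ to $gv$. Therefore
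$$|gT_n-T_n|\ge c|T_n|\operatorname{dist}(g,G').$$
If $g'\in G'$ is nearest to $g$, it follows that $|g'T_n-T_n|\le C|gT_n-T_n|$. Hence
$$\operatorname{dist}(g,H)\le C\big(|T_n|^{-1}+(R_n')^{-1}\big)|gT_n-T_n|. \qquad∎$$

In this situation put $N_n=(\mathfrak gT_n)^\perp$. We have $|\xi T_n|\ge R_n|\xi|$ for $\xi\perp\mathfrak h$. For fixed $\ell$ and large $n$, the map
$$G\times_H\{w\in N_n:|w|<\ell\}\to S,\qquad [g,w]\mapsto g(T_n+w), \tag{4.1}$$
is a diffeomorphism onto the $\ell$-neighbourhood of $GT_n$. It is an immersion because $|\xi w|\le C\ell R_n^{-1}|\xi T_n|$. To see that it is injective, suppose $g(T_n+w)=T_n+w'$. Then $g\in e^\xi H$ with $\xi\perp\mathfrak h$ small. Projecting the equation to $\mathfrak gT_n$ gives $|\xi T_n|\le C\ell|\xi|$, so $\xi=0$.

**Proposition 4.2.** *Let $(\phi_n,q_n)$ be flat jets on the unit ball $B$, and let $e_n\ge|q_n|^2$ be functions with $\limsup\int_Be_n\le1$. Assume that $\mu(\phi_n)\to0$ and $\sum_i\gamma_iq_{n,i}\to0$ in $L^2$, and that*
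$$\limsup\int\chi e_n+\nabla\chi\cdot J(\phi_n,q_n)\le0\qquad\text{for all }0\le\chi\in C_c^\infty(B).$$
*Then there are a stabilizer subgroup $H\subset G$, an $H$-invariant quaternionic subspace $S'\subset S$, and a Fueter map $u$ for $(H,S')$ such that, along a subsequence,*
$$\int\chi e_n\to\int\chi|\nabla u|^2,\qquad \int\chi|\nabla_\nu u|^2\le\liminf\int\chi|q_n(\nu)|^2$$
*for all such $\chi$ and all bounded vector fields $\nu$.*

*Proof.* **Step 1: the limit.** By (J2) and Lemma 4.1, choose $T_n$ and $H$ as above with $\operatorname{dist}(\phi_n,GT_n)$ bounded in $L^4$. Choose gauges in which $\phi_n=T_n+w_n$ and $|w_n|=\operatorname{dist}(\phi_n,GT_n)$. Then $w_n\in N_n$. We may assume that $\mathfrak gT_n$ converges to a subspace $V$. Let $\Pi$ be the projection to $V^\perp$.

Let $f\in C_c^\infty(S)$ be $H$-invariant. By (4.1), for large $n$ the formula $f_n(g(T_n+w))=f(w)$ defines a smooth $G$-invariant function, extended by zero. Its differential at $T_n+w$ is $df_w\circ\Pi+o(1)$, uniformly. Hence
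$$d(f\circ w_n)=df_{w_n}(\Pi q_n)+o(1)|q_n|.$$
The proof of (J3) now applies with $H$ in place of $G$. After $H$-valued gauge transformations, $w_n\to w$ almost everywhere and in $L^2$, $q_n\rightharpoonup q$, and $(w,\Pi q)$ is a jet for $H$. We may also assume $\mu(\phi_n)\to0$ almost everywhere.

**Step 2: the Fueter map.** Given $v\in V$, choose $\xi_n\perp\mathfrak h$ with $\xi_nT_n\to v$. Then $\xi_n\to0$. For $g\in H$,
$$\langle\mu_a(g\phi_n),\xi_n\rangle=\langle\mu_a(T_n),\xi_n\rangle+2\omega_a(\xi_nT_n,gw_n)+\langle\mu_a(gw_n),\xi_n\rangle .$$
In the limit, $\omega_a(v,gw(x))$ is independent of $g$ and of $x$, outside a null set. Also $w\perp V$. Put $S'=(\mathbb HV)^\perp$. It follows that $w=c+u$, where $c\in\mathbb HV$ is a constant fixed by $H$ and $u$ takes values in $S'$.

For $\xi\in\mathfrak h$ we have
$$\langle\mu_a(\phi_n),\xi\rangle=\langle\mu_a(w_n),\xi\rangle\to\langle\mu_a(u),\xi\rangle .$$
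So $u$ lies in the zero set of the moment map of $H$. Let $q'$ be the $S'$-component of $q$. Then $(u,q')$ is a jet, and $\sum\gamma_iq_i'=0$ because $S'$ is quaternionic. By Lemma 2.1, $u$ is a Fueter map. Its derivative is an orthogonal projection of $q$, which gives the asserted inequality.

**Step 3: no energy is lost.** Fix $\omega=\omega_a$. Choose a point $x_0$ where $w_n(x_0)$ converges and $\mu(\phi_n(x_0))\to0$. Let $h_n$ be given by Lemma 3.1 for $\phi_n(x_0)$. The $H$-invariant functions
$$z\mapsto\omega(T_n,z)-h_n(T_n+z)+h_n(T_n)$$
vanish at $0$, have bounded differentials there, and have uniformly Lipschitz differentials. A subsequence converges in $C^1_{\rm loc}$ to an $H$-invariant function $f$. Therefore
$$(\vartheta-dh_n)_{\phi_n}\to\eta:=\omega(w,\cdot)+df_w$$
almost everywhere, and in $L^2$ by the $L^4$ bound on $w_n$.

With $\xi_n$ as in Step 2, the left side takes the value $-\langle\mu_a(\phi_n),\xi_n\rangle\to0$ on the vector $\xi_n\phi_n\to v$. So $\eta$ annihilates $V$. Using (2.3), we obtain weakly in $L^1$
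$$\omega(\phi_n,q_n)-d(h_n\circ\phi_n)\rightharpoonup\eta(\Pi q)=\omega(u,\nabla u)+d\big(\omega(c,w)+f(w)\big).$$
Exact forms contribute terms $\sum_j\partial_jh_{ij}$ with $h_{ij}=-h_{ji}$ to $J_i$, and these are divergence free. By (3.2),
$$\limsup\int\chi e_n\le-\int\nabla\chi\cdot J(u,\nabla u)=\int\chi|\nabla u|^2\le\int\chi|q|^2\le\liminf\int\chi e_n. \qquad∎$$

## 5. Proof of Theorem A

**Lemma 5.1.** *Given $(G,S)$ and $\varepsilon>0$, there is $\tau_0>0$ such that every Fueter map on $B_1$ satisfies $\int_{B_\tau}|\nabla u|^2\le\varepsilon\tau^2\int_{B_1}|\nabla u|^2$ for all $\tau\le\tau_0$.*

*Proof.* Put $\theta(\rho)=\rho^{-2}\int_{B_\rho}|\nabla u|^2$, and let $\nu$ be the unit radial field. Testing $\operatorname{div}\Theta=0$ with radial fields gives the usual monotonicity formula
$$\theta(\rho)-\theta(\sigma)=2\int_{B_\rho\setminus B_\sigma}|x|^{-2}|\nabla_\nu u|^2 .$$
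If the lemma fails, there are Fueter maps with $\theta_n(1)=1$ and $\theta_n(\tau_n)\ge\varepsilon$, where $\tau_n\to0$. By the pigeonhole principle there are $\rho_n\in[2\tau_n,1]$ with $\theta_n(\rho_n)-\theta_n(\rho_n/2)\to0$.

Dilate $B_{\rho_n}$ to $B_1$ and apply Proposition 4.2. The limit $u$ has $\nabla_\nu u=0$ on $B_1\setminus B_{1/2}$. For a radial cutoff $\chi$ equal to $1$ on $B_{1/2}$, (3.2) gives the contradiction
$$\varepsilon/4\le\int\chi|\nabla u|^2=-\int\chi'\langle u,\nabla_\nu u\rangle=0. \qquad∎$$

Only finitely many pairs $(H,S')$ occur in Proposition 4.2, up to isomorphism. Indeed, $S$ has finitely many orbit types, and each stabilizer has finitely many isomorphism classes of quaternionic subrepresentations of $S$. So we can fix $\tau\in(0,\frac14)$ such that every Fueter map for any of these pairs satisfies
$$\int_{B_{2\tau}}|\nabla u|^2\le\tfrac14\tau^2\int_{B_1}|\nabla u|^2 .$$
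We also take $\tau$ so small that the Poincaré inequality for $|\phi|$ gives, for all jets on small balls in $M$,
$$\int_{B_{\tau\rho}}|\phi|^2\le\tfrac14\tau^2\int_{B_\rho}|\phi|^2+C\rho^2\int_{B_\rho}e. \tag{5.1}$$

**Claim.** *There is $\delta>0$ such that every jet satisfying (2.4) on $B_\rho(x)$, with $\rho\le\delta$, obeys*
$$\int_{B_{\tau\rho}}e\le\tfrac12\tau^2\int_{B_\rho}e+\delta^{-1}\Big(1+\int_{B_\rho}|\phi|^2+k\Big). \tag{5.2}$$

Suppose there are counterexamples with $\delta_n\to0$, and put $E_n=\int_{B_{\rho_n}}e$. Then $1+\int_{B_{\rho_n}}(|\phi|^2+k)\le\delta_nE_n$. In particular $E_n\to\infty$. Use normal coordinates and a radial gauge for $b$, and set
$$\tilde\phi_n(z)=\rho_nE_n^{-1/2}\phi(\rho_nz),\qquad \tilde p_n(z)=\rho_n^2E_n^{-1/2}p(\rho_nz).$$
On the unit ball,
$$\int|\tilde p_n|^2+\tfrac12E_n|\mu(\tilde\phi_n)|^2\to1,\qquad \rho_n\|\tilde\phi_n\|_{L^2}\to0,$$
and the rescaled $k$ tends to zero in $L^1$.

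The rescaled metric, frame, $b$ and $\mathcal R$ differ from the flat ones by $O(\rho_n^2)$. Replacing them by the flat ones changes the derivative by $o(1)$ in $L^2$. It changes the first inequality in (2.4), tested against a fixed $\chi$, by
$$O\big(\rho_n^2(\|\tilde p_n\|^2_{L^2}+\|\tilde\phi_n\|^2_{L^2})\big)=o(1).$$
So Proposition 4.2 applies. By the choice of $\tau$, the rescaled energy of $B_\tau$ is at most $\frac14\tau^2+o(1)$. This contradicts the failure of (5.2) and proves the claim.

Put $\Lambda=2/(\delta\tau^2)$ and $\mathcal Y(\rho)=\int_{B_\rho}(e+\Lambda|\phi|^2)$. For $\rho$ at most some fixed $\rho_0$, (5.1) and (5.2) give
$$\mathcal Y(\tau\rho)\le\tfrac34\tau^2\mathcal Y(\rho)+\delta^{-1}\Big(1+\int_{B_\rho}k\Big).$$
Define $\alpha$ by $\tau^{2\alpha}=3/4$. Iteration yields
$$\mathcal Y(\sigma)\le C(\sigma/\rho)^{2+2\alpha}\mathcal Y(\rho)+C\Big(1+\int_{B_\rho}k\Big)\qquad(\sigma\le\rho\le\rho_0). \tag{5.3}$$
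Integrating (2.4) over $M$ gives $\mathcal Y(\rho_0)\le C\int_M(|\Phi|^2+k)$. Theorem A follows. ∎

If $u$ is a Fueter section, apply (5.3) to $tu$ and let $t\to\infty$. This gives
$$\mathcal Y(\sigma)\le C(\sigma/\rho)^{2+2\alpha}\mathcal Y(\rho). \tag{5.4}$$
Apply Morrey's lemma to the functions $\operatorname{dist}(u,GT)$. It follows that *every Fueter section is of class $C^{0,\alpha}$, with scale invariant interior estimates.*

## 6. The limit and its singular set

**Proposition 6.1.** *Let $u\not\equiv0$ be a Fueter section on a connected open set. Then its zero set has Hausdorff dimension at most two.*

*Proof.* Given Corollary 3.3, we can use Almgren's frequency function and Federer's dimension reduction. About a given point, put
$$m(\rho)=\int_{\partial B_\rho}|u|^2,\qquad E(\rho)=\int_{B_\rho}|\nabla u|^2+\langle\mathcal Ru,u\rangle=\int_{\partial B_\rho}\langle u,\nabla_\nu u\rangle .$$
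We have $\int_{B_\rho}|u|^2\le C(\rho m+\rho^2\int_{B_\rho}|\nabla u|^2)$. Hence $\int_{B_\rho}|\nabla u|^2\le2E+C\rho m$ for small $\rho$, and $m(\rho)=0$ forces $u=0$ on $B_\rho$. From (3.2) and (3.3),
$$m'=\frac3\rho m+2E+O(\rho)m,\qquad E'=\frac2\rho E+2\int_{\partial B_\rho}|\nabla_\nu u|^2+O(\rho|E|+m).$$
So the frequency $\kappa=\rho E/m\ge-C\rho^2$ satisfies
$$\kappa'=\frac{2\rho}{m^2}\Big(m\int_{\partial B_\rho}|\nabla_\nu u|^2-E^2\Big)+O(\rho)(1+\kappa),\qquad \Big(\log\frac m{\rho^3}\Big)'=\frac{2\kappa}\rho+O(\rho). \tag{6.1}$$
By Cauchy–Schwarz, $e^{C\rho^2}(1+\kappa)$ is nondecreasing. Thus if $m$ is positive at one small radius, it is positive at all smaller radii. By connectedness, $u$ vanishes on no open set, and $\kappa_0=\lim_{\rho\to0}\kappa(\rho)$ exists at every point.

By (6.1), (5.4), (J3) and Lemma 2.1, the rescalings $u(\rho\,\cdot)/(\rho^{-3}m(\rho))^{1/2}$ subconverge, locally uniformly in $X$, to a Fueter map $u_0$ on $\mathbb R^4$ with $m(t)=t^{3+2\kappa_0}$. For $u_0$, (6.1) has no error terms, so equality holds in Cauchy–Schwarz. Thus $\sum x_i\nabla_iu_0=\kappa_0u_0$, and $|u_0|$ is homogeneous.

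Suppose the zero set has positive $\mathcal H^s$ measure for some $s>2$. Blow up at a point where it has positive upper $\mathcal H^s_\infty$-density. By uniform convergence, the zero set of $u_0$ also has positive $\mathcal H^s$ measure. Repeat this at a density point outside the subspace of translations preserving $|u_0|$. By homogeneity, each repetition enlarges that subspace.

We reach a Fueter map $u_0\not\equiv0$ with a zero, whose norm is homogeneous and invariant under translations along a hyperplane. The equality case of (6.1) then holds about every point of the hyperplane. Subtracting the resulting identities shows that the three derivatives along the hyperplane vanish. The Fueter equation forces the fourth to vanish. So $|u_0|$ is constant, a contradiction. ∎

**Proof of Theorem B(1).** Integrating (2.4) gives
$$\int_M|\nabla_{A_n}\phi_n|^2+\tfrac12r_n^2|\mu(\phi_n)|^2\le-\int_M\langle\mathcal R\phi_n,\phi_n\rangle+o(1). \tag{6.2}$$
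By (J3), after passing to a subsequence and changing gauge, $\phi_n\to u$ and $\nabla_{A_n}\phi_n\rightharpoonup p$ in $L^2$. We have $\|u\|_{L^2}=1$, $\mu(u)=0$ and $\sum\gamma_ip_i=0$. So $u$ is a Fueter section by Lemma 2.1.

By (3.2), the right side of (6.2) tends to $\int|\nabla u|^2\le\int|p|^2$. Hence $p=\nabla u$, the convergence is strong, and $r_n\mu(\phi_n)\to0$ in $L^2$. Therefore $r_n^{-1}F^+_{A_n}\to0$ in $L^2$. The remaining assertions follow from (5.4) and Proposition 6.1. In the three-dimensional case $u$ is $S^1$-invariant, so its zero set in $Y$ has dimension at most one. ∎

**Proof of Theorem C.** By the Jacobi identity, $|\mu(y)|^2$ is a positive multiple of $\sum|[y_i,y_j]|^2$. So $Z$ consists of commuting quadruples, and $(\mathbb H\otimes\mathfrak t)/W\to X$ is a homeomorphism. Let $\Sigma$ be the closed set of points near which $\dim G_u$ is not constant.

Fix $x_0$ and represent $u(x_0)$ by $T\in\mathbb H\otimes\mathfrak t$. The stabilizer $L$ of $T$ is the centralizer of a torus. Write $\mathfrak l=\mathfrak z\oplus\mathfrak l'$, with $\mathfrak z$ the centre and $\mathfrak l'$ semisimple. By continuity, on a small ball about $x_0$ we can represent $u$ by a measurable map to $\mathbb H\otimes\mathfrak t$ that stays close to $T$. Its derivative $\nabla u\in S^{G_u}$ also lies in $\mathbb H\otimes\mathfrak t$.

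We have $\mathbb H\otimes\mathfrak l\subset(\mathfrak gT)^\perp$. By the slice theorem, $L$-invariant functions on $\mathbb H\otimes\mathfrak l$ extend, near $T$, to $G$-invariant functions. Therefore $u=u_{\mathfrak z}+u'$, where $u'$ is a Fueter section for $(L,\mathbb H\otimes\mathfrak l')$ and $u_{\mathfrak z}$ is an ordinary $W^{1,2}$ solution of the Dirac equation. In particular $u_{\mathfrak z}$ is smooth.

On this ball $G_u=L_{u'}$, so $\dim G_u=\dim L$ exactly where $u'=0$. If $x_0\notin\Sigma$, then $u=u_{\mathfrak z}$ near $x_0$, with constant stabilizer $L$. If $x_0\in\Sigma$, then $u'\not\equiv0$. By Proposition 6.1, the points of the ball where $\dim G_u=\dim L$ then form a set of dimension at most two.

Treating each value of $\dim G_u$ separately, we cover $\Sigma$ by countably many such sets. Hence $\dim\Sigma\le2$. In particular $M\setminus\Sigma$ is connected, so the conjugacy class of the stabilizer is constant on it. ∎

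## 7. Uniform convergence

We prove Theorem B(2). By (1.1), $\Delta|\phi_n|^2\ge-C|\phi_n|^2$, so $|\phi_n|\le C$. Let $x_n\to x_0$. Fix a trivialization near $x_0$, let $T\in Z$ represent $u(x_0)$, and put
$$d_n=\operatorname{dist}(\phi_n,GT).$$
Since $u$ is continuous, it suffices to prove $d_n(x_n)\to0$. Constants may now depend on $T$.

**Step 1: convergence in the mean at scale $1/r_n$.** Theorem A gives
$$\rho^{-2}\int_{B_\rho(x_n)}|\nabla d_n|^2\le C\big(\rho^{2\alpha}+(r_n\rho)^{-2}\big).$$
Sum the Poincaré inequality over dyadic radii between $\ell/r_n$ and a fixed $\rho$. Letting $n\to\infty$ and then $\rho\to0$, we get
$$\limsup_n\ \operatorname{avg}_{B_{\ell/r_n}(x_n)}d_n\le C/\ell\qquad\text{for every }\ell\ge1. \tag{7.1}$$

From now on, dilate lengths by $r_n$ about $x_n$. Then $(A_n,\phi_n)$ solves (1.2) for geometric data converging to the flat data on $\mathbb R^4$. By Theorem A, $\limsup_n\int_{B_\ell}|\nabla\phi_n|^2\le C$, independently of $\ell$. So $d_n$ subconverges in $L^2_{\rm loc}$ to a function $d_\infty$ with $\nabla d_\infty\in L^2(\mathbb R^4)$. By (7.1) and the Sobolev inequality, $d_\infty\in L^4(\mathbb R^4)$.

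Let $h_{ij}=-h_{ji}$ be the functions of Lemma 3.1 for $T$ and $\omega_{ij}$. Put $J_i'=J_i+\sum_jdh_{ij}(\nabla_j\phi_n)$. We have
$$dh_{ij}(\nabla_j\phi_n)=e_j(h_{ij}\circ\phi_n)+dh_{ij}(b_j\phi_n).$$
The second derivatives of $h_{ij}\circ\phi_n$ cancel in the divergence, so $|\operatorname{div}(J'-J)|\le o(1)(1+|\nabla\phi_n|)$. Thus, on each fixed ball,
$$\operatorname{div}J'\ge\tfrac12|\nabla\phi_n|^2-o(1),\qquad |J'|\le Cd_n|\nabla\phi_n|. \tag{7.2}$$
Testing with $\chi^2$ and passing to the limit gives $\int\chi^2|\nabla d_\infty|^2\le C\int|\nabla\chi|^2d_\infty^2$. For standard cutoffs between $B_\ell$ and $B_{2\ell}$, the right side is at most $C\|d_\infty\|^2_{L^4(B_{2\ell}\setminus B_\ell)}$, which tends to zero. Hence $d_\infty=0$, and
$$d_n\to0\quad\text{in }L^2(B_1). \tag{7.3}$$

**Step 2: a second differential inequality.** It remains to exclude smaller regions where $d_n$ is large. Choose a smooth invariant function on $S$ that equals $\operatorname{dist}(\cdot,GT)^2$ near $GT$ and is positive away from $GT$. Let $s$ be its composition with $\phi=\phi_n$. Since $\phi$ is bounded, $s$ is comparable to $d_n^2$, and $|\nabla s|\le C\sqrt s\,(1+|\nabla\phi|)$.

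At a point where $s$ is small, choose the gauge so that $T$ is the point of $GT$ nearest to $\phi$. Write $\nabla_i\phi=v_i+v_i^\perp$ with $v_i\in\mathfrak gT$ and $v_i^\perp\perp\mathfrak gT$. The vectors $\gamma_iv_i$ are mutually orthogonal by (2.1). So the Dirac equation gives
$$\sum|v_i|^2=\Big|\sum\gamma_iv_i^\perp\Big|^2\le4\sum|v_i^\perp|^2 .$$
A similar use of the first order equation appears in [T4].

The Hessian of the squared distance therefore contributes
$$2\sum|v_i^\perp|^2+O(\sqrt s)|\nabla\phi|^2\ge\big(\tfrac25-C\sqrt s\big)|\nabla\phi|^2$$
to $\Delta s$. Also $\nabla^*\nabla\phi$ is bounded, by (1.1) and (1.2). Hence there are constants $s_0,C_1>0$ such that
$$\Delta s\ge\tfrac15|\nabla\phi|^2-C_1\mathbf 1_{\{s>s_0\}}|\nabla\phi|^2-C. \tag{7.4}$$

**Step 3: absorbing the negative term.** Let $s_1=e^{-\Lambda}s_0$ with $\Lambda\ge1$. Let $\lambda(s)$ be $0$ for $s\le s_1$, be $1$ for $s\ge s_0$, and be linear in $\log s$ in between. Then
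$$\sqrt s\,|\nabla\lambda(s)|\le C\Lambda^{-1}(1+|\nabla\phi|).$$
Test (7.2) with $\chi^2\lambda(s)^2$, where $\chi\in C_c^\infty(B_1)$. Young's inequality gives
$$\int_{s>s_0}\chi^2|\nabla\phi|^2\le\frac{C_2}{\Lambda^2}\int_{s>s_1}\chi^2|\nabla\phi|^2+C\int_{s>s_1}(\chi^2+|\nabla\chi|^2), \tag{7.5}$$
with $C_2$ independent of $\Lambda$. Fix $\Lambda$ so that $C_1C_2\Lambda^{-2}\le\frac1{10}$.

For $0<t\le s_1/2$, put $f=(\min(s,s_1)-t)_+$. Testing (7.4) with $\chi^2f$ gives
$$\int\chi^2|\nabla f|^2+\frac15\int\chi^2f|\nabla\phi|^2\le C_1(s_1-t)\int_{s>s_0}\chi^2|\nabla\phi|^2+2\int|\chi||\nabla\chi|f|\nabla s|+C\int\chi^2f .$$
Each of the first two terms on the right is at most
$$\frac1{10}\int\chi^2f|\nabla\phi|^2+C\int_{s>t}(\chi^2+|\nabla\chi|^2).$$
For the first, use (7.5) and the fact that $f=s_1-t$ on $\{s>s_1\}$. For the second, use Young's inequality. Therefore
$$\int|\nabla(\chi f)|^2\le C\int_{s>t}(\chi^2+|\nabla\chi|^2). \tag{7.6}$$

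**Step 4: De Giorgi iteration.** Fix $0<\varepsilon\le s_1/2$. Put $t_j=\varepsilon(1-2^{-j-1})$, and let $a_j$ be the volume of $\{s>t_j\}\cap B_{1/2+2^{-j-1}}$. Apply (7.6) with $t=t_j$ and a cutoff between consecutive balls. The embedding $W^{1,2}_0\subset L^4$ gives
$$\varepsilon^24^{-j}a_{j+1}^{1/2}\le C4^ja_j,\qquad\text{so}\qquad a_{j+1}\le C_\varepsilon256^ja_j^2 .$$
Thus $a_j\to0$ if $a_0$ is small enough, depending only on $C_\varepsilon$. By (7.3), this holds for large $n$. Hence $s\le\varepsilon$ on $B_{1/2}$ for large $n$, and $d_n(x_n)\to0$. ∎

## 8. Convergence of the connections

We prove Theorem B(3). A subscript $\mathfrak h$ denotes the component in the stabilizer algebra of the relevant point of $Z$.

**Lemma 8.1.** *Let $T\in Z$ be regular. Near $GT$, the set $Z$ is a submanifold consisting of regular points, with $T_yZ=\mathfrak gy\oplus S_0(y)$. Write a nearby point of $S$ as $z=y+v+\psi$, where $y\in Z$ is nearest to $z$, $v\in\bigoplus_aI_a\mathfrak gy$ and $\psi\in S_1(y)$. Then*
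$$|v|+|\psi|^2\le C|\mu(z)|,\qquad \mu_{\mathfrak h}(z)=\mu_{\mathfrak h}(v)+\mu_{\mathfrak h}(\psi).$$

*Proof.* Let $N'$ be the part of $(\mathfrak gT)^\perp$ annihilated by $\mathfrak h_T$. On $T+N'$, the map $\mu$ takes values in the $\mathfrak h_T$-invariant part of $\mathbb R^3\otimes\mathfrak h_T^\perp$. By (2.1), it is a submersion onto that space at $T$, with kernel $S_0(T)$.

By the slice theorem, the points $y\in Z$ near $GT$ with $\dim\mathfrak h_y=\dim\mathfrak h_T$ therefore form a submanifold $Z_0$, with tangent spaces $\mathfrak gy\oplus S_0(y)$. By continuity, $|\mu_{\mathfrak h}(\psi)|\ge c|\psi|^2$ on $S_1(y)$ for all these $y$.

Decompose $z$ using the nearest point of $Z_0$. Then $\mu(z)=d\mu_y(v)+\mu(v+\psi)$. The first term has no $\mathfrak h_y$-component and has norm at least $c|v|$. The $\mathfrak h_y$-component of the second is $\mu_{\mathfrak h}(v)+\mu_{\mathfrak h}(\psi)$. Hence
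$$|\psi|^2\le C(|\mu(z)|+|v|^2),\qquad |v|\le C(|\mu(z)|+|v|^2+|\psi|^2).$$
For small $v$ these give the estimate. In particular $Z=Z_0$ near $GT$. ∎

Fix a sufficiently small constant $\varepsilon_0$ for Uhlenbeck's gauge fixing theorem [U]. Let $\varrho_n(x)$ be the largest $\rho\le\rho_0$ with
$$\rho^2\sup_{B_\rho(x)}|F^+_{A_n}|+\|F_{A_n}\|_{L^2(B_\rho(x))}\le\varepsilon_0 .$$
On such a ball, a Coulomb gauge and the bound on $F^+$ give interior $W^{1,p}$ bounds for $A_n$, for every $p<\infty$ (compare [DK, §2.3]). The Dirac equation then gives $W^{2,p}$ bounds for $\phi_n$.

It suffices to show that $\varrho_n$ is locally uniformly bounded below on $U$. Uhlenbeck's weak compactness theorem then gives the convergence. Lemma 8.1 and the bound on $F^+_{A_n}=r_n^2\mu(\phi_n)$ give $\operatorname{dist}(\phi_n,\mathbf Z)\le C/r_n$.

**Step 1: blowing up.** Suppose there is no such lower bound. The usual point selection argument gives $x_n\to x_0\in U$ and $\ell_n\to\infty$ such that $\rho_n=\varrho_n(x_n)\to0$ and $\varrho_n\ge\rho_n/2$ on $B_{\ell_n\rho_n}(x_n)$. Dilate by $1/\rho_n$ and put $R_n=r_n\rho_n$. Then
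$$f_n:=F^+_{A_n}=R_n^2\mu(\phi_n),\qquad |f_n|\le4\varepsilon_0\ \text{ on }B_{\ell_n},\qquad \sup_{B_1}|f_n|+\|F_{A_n}\|_{L^2(B_1)}=\varepsilon_0. \tag{8.1}$$
Modulo gauge and a subsequence, $A_n\rightharpoonup A_\infty$ in $W^{1,p}_{\rm loc}(\mathbb R^4)$ and $\phi_n\to\phi_\infty$ in $C^1_{\rm loc}$.

By B(2), $\phi_\infty$ takes values in the single orbit $u(x_0)$, so $|\phi_\infty|$ is constant. Since $\frac12\Delta|\phi_n|^2\ge|\nabla\phi_n|^2-o(1)$, the section $\phi_\infty$ is parallel. Thus $\nabla\phi_n\to0$ locally uniformly, and $F_{A_\infty}$ takes values in the stabilizer algebra of $\phi_\infty$.

**Step 2: $f_n\to0$ locally uniformly.** This is clear if $R_n$ is bounded, so assume $R_n\to\infty$. Write $\phi_n=y_n+v_n+\psi_n$ as in Lemma 8.1. Then $|v_n|\le CR_n^{-2}$ and $|\psi_n|\le CR_n^{-1}$.

We have $\psi_n=P(y_n)(\phi_n-y_n)$, where $P(y)$ is the projection to $S_1(y)$. This projection commutes with the $\gamma_i$ and annihilates $\nabla y_n\in T_{y_n}Z$. The Dirac equation therefore gives
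$$|D_{A_n}\psi_n|\le C|\nabla\phi_n||\phi_n-y_n|=o(R_n^{-1}).$$
So $R_n\psi_n$ subconverges locally uniformly to a bounded section $\psi$ of $S_1(\phi_\infty)$ with $D_{A_\infty}\psi=0$. By Lemma 8.1, $(f_n)_{\mathfrak h}\to\mu_{\mathfrak h}(\psi)$, so $F^+_{A_\infty}=\mu_{\mathfrak h}(\psi)$. The Weitzenböck formula and regularity of $u(x_0)$ give
$$\Delta|\psi|^2\ge c|\psi|^4\qquad\text{on }\mathbb R^4 .$$
Test with $\chi^4$, where $\chi$ is a cutoff between $B_\ell$ and $B_{2\ell}$. This gives
$$\int\chi^4|\psi|^4\le C\Big(\int_{B_{2\ell}\setminus B_\ell}\chi^4|\psi|^4\Big)^{1/2}.$$
It follows first that $\psi\in L^4$, and then that $\psi=0$. Hence $(f_n)_{\mathfrak h}\to0$ locally uniformly.

By (2.1), $|\gamma(\zeta)y_n|\ge c|\zeta|$ whenever $\zeta_{\mathfrak h}=0$. So $|\gamma(f_n)\phi_n|\ge c|f_n|-o(1)$. Now differentiate $f_n=R_n^2\mu(\phi_n)$ twice and use $\nabla^*\nabla\phi_n=-\gamma(f_n)\phi_n+o(1)$. We obtain
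$$\tfrac12\Delta|f_n|^2\ge2R_n^2\big(|\gamma(f_n)\phi_n|^2-C|\nabla\phi_n|^2-o(1)\big)\ge R_n^2\big(c|f_n|^2-o(1)\big).$$
Given $x_1$, the function $|f_n|^2-|x-x_1|^2$ has an interior maximum on $B_1(x_1)$, because $4\varepsilon_0<1$. At that maximum the last inequality gives $|f_n|^2\le o(1)+CR_n^{-2}$. The same bound follows at $x_1$, locally uniformly in $x_1$.

**Step 3: the contradiction.** By Step 2 and elliptic estimates in Coulomb gauge, the curvatures converge strongly in $L^2_{\rm loc}$. So $A_\infty$ is anti-self-dual, and $\|F_{A_\infty}\|_{L^2(B_1)}=\varepsilon_0$ by (8.1). We show that $F_{A_\infty}=0$ in each case.

(a) Here $|F_{A_n}|\le C|F^+_{A_n}|\to0$.

(b) Here the stabilizer algebra is zero.

(c) Let $\mathcal F$ be the curvature of $A_n+i\Phi_n$. By (1.3), its real part is anti-self-dual and its imaginary part is self-dual. So $\int_M|\mathcal F|^2=-\operatorname{Re}\int_M\langle\mathcal F\wedge\mathcal F\rangle$ is a fixed characteristic number. The Jacobi identity gives $|[\Phi\wedge\Phi]^-|=|[\Phi\wedge\Phi]^+|$. Hence $|F_{A_n}|\le|\mathcal F|+C|F^+_{A_n}|$, and $F_{A_\infty}\in L^2(\mathbb R^4)$.

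The stabilizer algebras of $\phi_\infty$ form a parallel subbundle of the adjoint bundle. They are abelian and contain the curvature, so this subbundle is flat. The components of $F_{A_\infty}$ are therefore $L^2$ harmonic forms on $\mathbb R^4$, and they vanish.

This completes the proof of Theorem B. ∎

## 9. Proof of Theorem D

Restrict a solution of (1.4) to the slices $N\times\{z\}$. This gives pairs $(A_z,B_z)$ for the adjoint case of (1.2), up to a constant rescaling of $B$. They have no component in the scalar summand of $\mathbf V$.

The dimensional reductions in [H, §4] express the failure of these pairs to solve (1.2) linearly in $\iota_{\partial_j}F_A$ and $\nabla_{\partial_j}B$. For example, if $\dim N=4$, the two errors are $\iota_vF_A$ and $\nabla_vB$. Hence
$$\int_{\mathbb D}\int_Nk(A_z,B_z)\,dz\le C\mathcal E .$$
Let $\delta(z,z')$ be the $L^2(N)$ distance between the pointwise gauge orbits $[B_z]$ and $[B_{z'}]$. Integrating $\nabla B$ along segments gives
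$$\int_{\mathbb D}\int_{\mathbb D}\delta(z,z')^2\,dz\,dz'\le C\mathcal E .$$

For the sequence in (1), we can therefore choose $z_n\in\mathbb D$ with
$$\int_Nk(A_{n,z_n},B_{n,z_n})+\int_{\mathbb D}\delta_n(z,z_n)^2\,dz=o(r_n^2).$$
Then $\|B_{n,z_n}\|_{L^2(N)}/r_n\to\operatorname{vol}(\mathbb D)^{-1/2}$. Theorem B(1), applied to these slices, gives a nonzero multivalued harmonic form. The bound on $\delta_n$ extends the convergence to $N\times\mathbb D$. This proves (1).

If $N$ carries no such form, (1) shows by contradiction that $\|B\|_{L^2}^2\le C(1+\mathcal E)$ for all solutions. Since $v$ is parallel, solutions of (1.4) satisfy the Yang–Mills–Higgs equation
$$\nabla_A^*\nabla_AB+c\sum_a\operatorname{ad}(B_a)^*\operatorname{ad}(B_a)B+\mathcal RB=0,\qquad c>0,$$
where $\mathcal R$ depends only on the metric; see [W, §5]. One obtains it by differentiating the second equation in (1.4) along $v$, substituting the first, and applying the four-dimensional Weitzenböck formula. Thus $\Delta|B|^2\ge-C|B|^2$, and the mean value inequality proves (2). ∎
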